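\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{ex}{Example}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}

\title{Asymptotics of Dirichlet Eigenvalues for\\ General H\"ormander Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

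\begin{abstract}
Let $\lambda_k$ be the Dirichlet eigenvalues of a H\"ormander operator $\sum X_i^*X_i$ on a bounded open set $\Omega$. Chen and Chen found the asymptotics of $\lambda_k$ when $\partial\Omega$ is smooth and non-characteristic and the points of maximal homogeneous dimension form a set of positive measure. We remove the last hypothesis and obtain an asymptotic equivalent of $\lambda_k$ for every smooth H\"ormander system, with no assumption on the singular set. The formula is an integral of spectral densities of half-spaces in quotients of a free nilpotent group. We also treat characteristic boundaries. On every smooth domain, $\lambda_k^{-1/2}$ is comparable to the largest radius of $k$ disjoint subunit balls in $\Omega$. The Fefferman--Phong estimate follows for non-characteristic domains, and we show that it can fail on a disc. For real analytic vector fields on any bounded subanalytic open set, the counting function satisfies $N(\lambda)\sim c\lambda^{\gamma}(\log\lambda)^{\beta}$ with $\gamma$ rational and $\beta$ an integer.
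\end{abstract}

\section{Introduction and Main Results}

Let $n\ge2$, and let $X=(X_1,\dots,X_m)$ be real $C^\infty$ vector fields on a connected open set $W\subset\R^n$. We always assume H\"ormander's condition \cite{Hor}:

\smallskip
(H): For some integer $Q$, the commutators of $X_1,\dots,X_m$ of length at most $Q$ span $\R^n$ at every point of $W$.
\smallskip

Let $\Omega\subset\subset W$ be open and non-empty, and let $H^1_{X,0}(\Omega)$ be the completion of $C_0^\infty(\Omega)$ for the norm $(\|u\|_2^2+\|Xu\|_2^2)^{1/2}$. Its elements are extended by zero. The form $\|Xu\|_2^2$ on this space defines the Dirichlet realization of $-\triangle_X=\sum_iX_i^*X_i$. We write $0<\lambda_1\le\lambda_2\le\cdots$ for its eigenvalues, $\phi_k$ for real orthonormal eigenfunctions, $h_D(x,y,t)$ for its heat kernel, and $N(\lambda)=\#\{k:\lambda_k\le\lambda\}$. The subunit metric is $d_X$, and its balls are $B(x,r)$. The notation $f\approx g$ means that $f/g$ lies between two positive constants, and $f\sim g$ means that $f/g\to1$. Three classes of problems will be considered.

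\smallskip
(S): $\Omega=\{\varrho>0\}$ and $\partial\Omega=\{\varrho=0\}$, where $\varrho\in C^\infty(W)$ and $d\varrho\ne0$ on $\partial\Omega$.

(NC): (S) holds and $\partial\Omega$ is non-characteristic, that is, $X\varrho\neq0$ on $\partial\Omega$.

(An): The $X_i$ are real analytic and $\Omega$ is subanalytic.
\smallskip

Condition (An) allows characteristic points, corners, cusps and slits.

Let $\nu_j(x)$ be the rank at $x$ of the commutators of length at most $j$, with $\nu_0=0$. Put $\nu(x)=\sum_jj(\nu_j(x)-\nu_{j-1}(x))$ and $\tilde\nu=\max_{\overline\Omega}\nu$. When all $\nu_j$ are constant, M\'etivier \cite{Met} proved that $\lambda_k\sim ck^{2/\tilde\nu}$. Assuming only (NC), Chen and Chen \cite{CC} proved that $ck^{2/\tilde\nu}\le\lambda_k\le Ck^{2/n}$ and
\begin{equation}\label{1-1}
\lim_{\lambda\to\infty}\lambda^{-\tilde\nu/2}N(\lambda)=\frac1{\Gamma(\tilde\nu/2+1)}\int_H\gamma_0(x)\,dx,\qquad H=\{x\in\Omega:\nu(x)=\tilde\nu\},
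\end{equation}
for a positive function $\gamma_0$. This determines the asymptotics of $\lambda_k$ only if $|H|>0$.

More is known on closed manifolds. Fefferman and Phong \cite{FP} proved there that
\begin{equation}\label{1-2}
N(\lambda)\approx\int\frac{dx}{|B(x,\lambda^{-1/2})|}.
\end{equation}
Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT} obtained $N(\lambda)\sim c\lambda^\gamma(\log\lambda)^\beta$ in two situations: when the singular set is stratified by equisingular submanifolds along which the structure is nilpotentizable, and when the structure is real analytic. They also showed by examples that smooth structures can have much more complicated Weyl laws. For the Dirichlet problem, Chen, Chen and Li \cite{CCL} treated vector fields that are homogeneous under a family of dilations, on bounded domains containing the origin. They proved \eqref{1-2} and $N(\lambda)\approx\lambda^\gamma(\log\lambda)^\beta$ in that case, and they describe the validity of \eqref{1-2} for general Dirichlet problems as a longstanding open problem.

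Our main purpose is to find an equivalent of $\lambda_k$ under (NC) alone. Since no fixed scale of functions can serve for all smooth $X$, the answer is an integral of a universal density, which we now describe.

Let $\fg$ be the free nilpotent Lie algebra of step $Q$ with generators $e_1,\dots,e_m$, and let $G=\exp\fg$ carry the Haar measure $da$. Complete the generators to a basis $e_1,\dots,e_\ell$ of iterated brackets, of lengths $d_1\le\dots\le d_\ell$, and declare this basis orthonormal. We identify $\R^m$ with the span of the generators. Let $Y_i$ be the commutator of the $X_j$ corresponding to $e_i$. For $a\in\fg$ and $r>0$ put
\[
V_r(a)=\sum_{i=1}^\ell r^{d_i}a_iY_i,\qquad A_{x,r}:\fg\to\R^n,\quad A_{x,r}a=V_r(a)(x).
\]
The map $A_{x,r}$ is onto. We define
\begin{equation}\label{1-3}
J(x,r)=\det(A_{x,r}A_{x,r}^T)^{1/2},\qquad \fk(x,r)=\ker A_{x,r},\qquad \Phi(r)=\int_\Omega\frac{dx}{J(x,r)}.
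\end{equation}
One has $J(x,r)\approx|B(x,r)|$. Under (NC) we also put
\[
\omega(x,r)=\frac{rX\varrho(x)}{\varrho(x)}\in\R^m,\qquad \fd(x,r)=(\fk(x,r),\omega(x,r))\in\mathrm{Gr}\times\R^m .
\]
Here $\mathrm{Gr}$ is the Grassmannian of subspaces of codimension $n$ in $\fg$, metrized through orthogonal projections.

For $\omega\in\R^m$ let $G_\omega=\{\exp a:1+\langle\omega,a\rangle>0\}$. This is a half-space, or all of $G$ if $\omega=0$. Let $h_\omega(g,t)$ be the Dirichlet heat kernel on $G_\omega$ of the left invariant operator $e_1^2+\dots+e_m^2$, taken between the identity and $g$, and extended by zero. Set
\[
\kappa_t(\fk,\omega)=\int_{\fk}h_\omega(\exp a,t)\,da,
\]
where $da$ is now the Euclidean measure of $\fk$. Our first result describes $h_D$ uniformly across the singular set.

\begin{theorem}\label{thm1}
Assume (NC). For all $t,\eta>0$,
\begin{equation}\label{1-4}
\lim_{r\to0}\ \sup_{\varrho(x)\ge\eta r}\big|J(x,r)h_D(x,x,tr^2)-\kappa_t(\fd(x,r))\big|=0 .
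\end{equation}
Moreover, as $r\to0$,
\begin{equation}\label{1-5}
\sum_{k\ge1}e^{-r^2\lambda_k}=\int_\Omega\frac{\kappa_1(\fd(x,r))}{J(x,r)}\,dx+o(\Phi(r)).
\end{equation}
\end{theorem}

The next theorem gives the order of $\lambda_k$ and allows characteristic points. It shows in particular that the remainder in \eqref{1-5} is of lower order. Put
\[
\delta(x)=d_X(x,W\setminus\Omega),\qquad \Omega(r)=\{x\in\Omega:\delta(x)>r\},\qquad \Theta(r)=\int_{\Omega(r)}\frac{dx}{J(x,r)} .
\]
Let $\rho_k$ be the supremum of the radii $r$ for which $\Omega$ contains $k$ disjoint balls $B(x_i,r)$.

\begin{theorem}\label{thm2}
Assume (S) or (An). Then $\lambda_k\approx\rho_k^{-2}$ for $k\ge1$, and there is $C$ such that, for large $\lambda$,
\begin{equation}\label{1-6}
C^{-1}\Theta(C\lambda^{-1/2})\le N(\lambda)\le C\,\Theta(C^{-1}\lambda^{-1/2}).
\end{equation}
Under (NC) we have $N(\lambda)\approx\Phi(\lambda^{-1/2})$ for large $\lambda$, so that \eqref{1-2} holds on $\Omega$.
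\end{theorem}

A \emph{model} is a pair $\fm=(\fh,\omega)\in\mathrm{Gr}\times\R^m$ such that $\fh$ is a subalgebra and $\omega\perp\fh$. The models form a closed set. Let $M_\fh=\exp(\fh)\backslash G$, with base point $o$. We give it the invariant measure $\mu_\fh$ whose density at $o$ is the Euclidean volume of $\fg/\fh\simeq\fh^\perp$. The generators induce vector fields $\hat X_1,\dots,\hat X_m$ on $M_\fh$. Let $h_\fm$ be the Dirichlet heat kernel of $\sum\hat X_i^2$ on $\Omega_\fm=\exp(\fh)\backslash G_\omega$. The spectral measure $\sigma_\fm$ at $o$ and the density $w$ are defined by
\[
h_\fm(o,o,t)=\int_{[0,\infty)}e^{-ts}\,d\sigma_\fm(s),\qquad w(\fm)=\sigma_\fm([0,1]).
\]
The function $w$ is bounded and Borel, and it depends neither on $X$ nor on $\Omega$.

Let $\fm(x,r)$ be a model nearest to $\fd(x,r)$, chosen Borel in $x$. More generally, we allow any Borel choice of models such that, for every $\eps>0$,
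\begin{equation}\label{1-7}
\int_{\{x\in\Omega\,:\,\dist(\fm(x,r),\fd(x,r))>\eps\}}\frac{dx}{J(x,r)}=o(\Phi(r))\qquad(r\to0).
\end{equation}
We shall see that nearest models have this property. Define
\begin{equation}\label{1-8}
\cW(\lambda)=\int_\Omega\frac{w(\fm(x,\lambda^{-1/2}))}{J(x,\lambda^{-1/2})}\,dx .
\end{equation}
Our main result is the following.

\begin{theorem}\label{thm3}
Assume (NC). For each $\eps\in(0,1)$ and all sufficiently large $\lambda$,
\begin{equation}\label{1-9}
N((1-\eps)\lambda)\le\cW(\lambda)\le N((1+\eps)\lambda).
\end{equation}
Consequently,
\begin{equation}\label{1-10}
\lambda_k\sim\inf\{\lambda\ge1:\cW(\lambda)\ge k\}\qquad\text{as }k\to\infty .
\end{equation}
If moreover $\cW(\lambda')/\cW(\lambda)\to1$ whenever $\lambda\to\infty$ and $\lambda'/\lambda\to1$, then $N(\lambda)\sim\cW(\lambda)$.
\end{theorem}

For analytic data we obtain an exact growth law without any condition on the characteristic set.

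\begin{theorem}\label{thm4}
Assume (An). There are $c>0$, a rational number $\gamma\in[n/2,\tilde\nu/2]$ and an integer $\beta\ge0$ such that
\[
N(\lambda)\sim c\lambda^\gamma(\log\lambda)^\beta,\qquad \lambda_k\sim\Big(\frac{\gamma^\beta k}{c(\log k)^\beta}\Big)^{1/\gamma}.
\]
Furthermore, the probability measures $N(\lambda)^{-1}\sum_{\lambda_k\le\lambda}\phi_k^2\,dx$ converge weakly on $\overline\Omega$.
\end{theorem}

\begin{remark}
Theorem \ref{thm3} has the same hypotheses as \eqref{1-1}. It requires no condition on $|H|$, and no stratification, nilpotentizability, homogeneity or analyticity. Example \ref{ex1} evaluates \eqref{1-8} for a family containing an arbitrary smooth function. Half-spaces enter the formula because the boundary layer need not be negligible. For instance, let $X=(\partial_1,x_1^2\partial_2)$ and let $\partial\Omega$ contain a segment of $\{x_1=0\}$. Then $J\approx r^2(x_1^2+r^2)$, and $\{0<\varrho<r\}$ carries a fixed fraction of $\Phi(r)$.
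\end{remark}

\begin{remark}
Since $cr^{\tilde\nu}\le J\le Cr^n$, Theorem \ref{thm2} extends the bounds $ck^{2/\tilde\nu}\le\lambda_k\le Ck^{2/n}$ of \cite{CC} to all smooth domains. Together with Example \ref{ex2}, it answers the question recalled in \cite{CCL}: estimate \eqref{1-2} holds under (NC), and one characteristic point can destroy it. Theorem \ref{thm4} extends the leading term of the analytic Weyl law of \cite{CHT} to the Dirichlet problem. On subanalytic domains, it also replaces the order of magnitude in \cite{CCL} by an equivalent and removes the homogeneity assumption.
\end{remark}

\begin{remark}
We obtain leading terms only, whereas \cite{CHT} gives full expansions of the heat trace. Formula \eqref{1-10} holds for every $X$ under (NC), but we do not know whether the extra hypothesis is needed for $N\sim\cW$. For smooth non-analytic data with characteristic points we prove only Theorem \ref{thm2}.
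\end{remark}

\begin{remark}
Several ideas below are due to others. The use of $\fg$ goes back to Rothschild and Stein \cite{RS}. Limits in which the base point moves with the scale appear in the work of Helffer and Nourrigat \cite{HN}, and Mohsen \cite{Moh} identified the corresponding tangent cones as the spaces $M_\fh$. Proposition \ref{blow} is a version in coordinates of that description, which we prove in the form needed here. Our passage to the limit in the Dirichlet condition follows the scheme of Mosco \cite{Mos}. Counting eigenvalues by subunit balls comes from \cite{FP}. Subanalytic geometry and resolution of singularities were brought to this subject in \cite{CHT} and \cite{CCL}.
\end{remark}

The paper is organized as follows. Section 2 collects known estimates. Section 3 constructs the rescaling charts, and Section 4 controls the boundary layer. Section 5 proves the convergence of the rescaled Dirichlet heat kernels. Theorems \ref{thm1}--\ref{thm3} are proved in Section 6 and Theorem \ref{thm4} in Section 7. Section 8 contains two examples.

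\section{Preliminaries}

\subsection{Subunit balls and heat kernel estimates}

Fix a compact neighborhood $W_0\subset W$ of $\overline\Omega$ which is a finite union of cubes, and a small $b_0\in(0,1)$. For $x\in W_0$ put
\[
\Psi_{x,r}(a)=\exp(V_r(a))x,\qquad\text{defined for }\ \textstyle\sum_ir^{2d_i}a_i^2\le b_0^2 .
\]
In this subsection $x\in W_0$, radii are at most a small $r_0\le b_0$, and the constants are independent of $x$ and $r$.

\begin{proposition}[Nagel--Stein--Wainger]\label{nsw}
We have $|B(x,r)|\approx J(x,r)$ and
\[
B(x,r/C)\subset\Psi_{x,r}(\{|a|\le1\})\subset B(x,Cr).
\]
\end{proposition}

\begin{proof}
See \cite{NSW}. By the Cauchy--Binet formula, $J(x,r)^2$ is the sum of the squares of the quantities $r^{d_{i_1}+\dots+d_{i_n}}\det(Y_{i_1},\dots,Y_{i_n})(x)$, $i_1<\dots<i_n$. Hence $J$ is comparable to the volume polynomial used there.
\end{proof}

It follows that $J(x,r)\le J(x,sr)\le s^{nQ}J(x,r)$ for $s\ge1$, so Lebesgue measure is doubling on small balls. Also $J(y,r)\approx J(x,r)$ if $d_X(x,y)\le Rr$, with constants depending on $R$. On $\overline\Omega$ we have $cr^{\tilde\nu}\le J(x,r)\le Cr^n$; see \cite[(2.13)]{CC}. Rescaling $a$ gives
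\begin{equation}\label{2-1}
\Psi_{x,r}(\{|a|\le\min(s,s^Q)\})\subset B(x,Csr)\qquad(sr\le r_0).
\end{equation}

\begin{proposition}[Poincar\'e and Sobolev inequalities]\label{sob}
There is $q>2$ such that, for $B=B(x,r)$ and $u\in H^1_{X,0}(\Omega)$ with mean $u_B$ on $B$,
\[
\int_B|u-u_B|^2\le Cr^2\int_B|Xu|^2,\qquad
\Big(\frac1{|B|}\int_B|u|^q\Big)^{2/q}\le\frac C{|B|}\int_{B(x,2r)}\big(r^2|Xu|^2+|u|^2\big).
\]
\end{proposition}

\begin{proof}
See \cite{Jer} and \cite{SC,St}.
\end{proof}

\begin{proposition}\label{heat}
The kernel $h_D(x,y,t)=\sum_ke^{-\lambda_kt}\phi_k(x)\phi_k(y)$ is smooth on $\Omega\times\Omega\times(0,\infty)$, and
\begin{equation}\label{2-2}
0\le h_D(x,y,r^2)\le C/J(x,r).
\end{equation}
There is $\alpha>0$ such that every bounded solution of $\partial_tu=\triangle_Xu$ in $B(x,r)\times(t-r^2,t+r^2)$ satisfies
\begin{equation}\label{2-3}
|u(y,t)-u(x,t)|\le C\big(d_X(x,y)/r\big)^\alpha\sup|u|,\qquad y\in B(x,r).
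\end{equation}
\end{proposition}

\begin{proof}
Smoothness follows from \cite{Hor}. Extend $X$ from a neighborhood of $\overline\Omega$ to $\R^n$ as in \cite[Section 5]{CC}. Then \eqref{2-2} follows from domain monotonicity and the Gaussian upper bound of \cite{KS}. Estimate \eqref{2-3} follows from the parabolic Harnack inequality, which holds by doubling and the Poincar\'e inequality \cite{SC,St}.
\end{proof}

We also use three standard facts \cite{GN1,GN2}. Truncation obeys the usual chain rule. One has $|Xd_X(x,\cdot)|\le1$ almost everywhere. Finally, a function $u$ with $u,Xu\in L^2$ and compact support in $\Omega$ belongs to $H^1_{X,0}(\Omega)$.

\subsection{Subanalytic sets}

\emph{Definable} means globally subanalytic. We refer to \cite{DM} for the following facts. Bounded subanalytic subsets of $\R^n$ are definable, and first order formulas preserve definability. Definable sets have finite analytic stratifications. The boundary of a definable subset of $\R^n$ has dimension less than $n$, and closure preserves dimension. A bounded definable set of dimension at most $k$ has finite Hausdorff measure $\mathcal H^k$.

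Under (An), the map $(x,b)\mapsto\exp(V_1(b))x$ is analytic near $W_0\times\{|b|\le b_0\}$. Therefore $\Psi_{x,r}(a)$ is definable in $(x,r,a)$. So are $J(x,r)$ and the orthogonal projection onto $\fk(x,r)$.

\begin{proposition}\label{omin}
\begin{enumerate}
\item[(i)] Let $F_j$ be non-empty compact members of a definable family of subsets of a Euclidean ball, and let $F_j\to F$ in the Hausdorff metric. Then $F$ is definable, $\dim F\le\max_j\dim F_j$, and $|F\setminus F_j|\to0$.
\item[(ii)] Let $f(x,r)\ge0$ be definable and integrable in $x$ for each small $r>0$. Then either $\int f(x,r)\,dx=0$ for all small $r$, or $\int f(x,r)\,dx\sim cr^a|\log r|^b$ as $r\to0$, with $c>0$, $a\in\mathbb Q$ and an integer $b\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For the first two assertions of (i), see \cite{LS,vdD}. For the third, every subsequence has a further subsequence along which $\partial F_j$ converges to a set $F'$. By the dimension bound, $|F'|=0$. A point of $F\setminus F'$ is the center of a ball which, for large $j$, meets $F_j$ and misses $\partial F_j$. This ball lies in $F_j$, and dominated convergence applies.

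By \cite{CLR,CM}, the integral in (ii) is a polynomial in definable functions of $r$ and logarithms of positive definable functions of $r$. Definable functions of one variable have convergent Puiseux expansions at $0$. Thus the integral is a polynomial in $\log r$ whose coefficients are convergent Puiseux series, and (ii) follows.
\end{proof}

\section{Rescaling of the vector fields at moving points}

\subsection{The limit vector fields}

Let $\fh\in\mathrm{Gr}$ and $\fg^i=\mathrm{span}(e_i,\dots,e_\ell)$, so that $[\fg,\fg^i]\subset\fg^{i+1}$. Let $\fv$ be the span of those $e_i$ which do not belong to $\fh+\fg^{i+1}$. Descending induction gives $\fg^i=(\fg^i\cap\fh)\oplus(\fg^i\cap\fv)$. Hence the projection $P:\fg\to\fv$ along $\fh$ preserves every $\fg^i$. For $v\in\fv$ and $a\in\fg$ put
\[
U(v)=P\int_0^1e^{s\ad v}\,ds\,\Big|_{\fv},\qquad \hat a(v)=U(v)^{-1}Pe^{\ad v}a .
\]
Since $U(v)$ is unipotent, $\hat a$ is a polynomial vector field on $\fv$. These fields span $\fv$ at every point. Moreover $\hat a(0)=Pa$, and $\hat v(sv)=v$ for $v\in\fv$. We write $\hat X_i=\hat e_i$ for $i\le m$, and $\BB_R=\{v\in\fv:|v|<R\}$.

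\begin{lemma}\label{tri}
\begin{enumerate}
\item[(i)] The fields $\hat a$ are complete and divergence free. If $|a(s)|\le R$, solutions of $\dot v=\widehat{a(s)}(v)$ starting in $\BB_R$ stay, for $0\le s\le1$, in a ball depending only on $R$ and $\fh$.
\item[(ii)] There are weights $w_i>0$ such that, for every $\chi\in C_0^\infty(\fv)$, the functions $\chi_R(v)=\chi((R^{-w_i}v_i)_i)$ satisfy
$\|\hat X_k\chi_R\|_\infty+\|\hat X_k^2\chi_R\|_\infty=O(1/R)$ as $R\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operators defining $\hat a(v)$ pass to the quotient by $\fg^{i+1}$, in which $\fg^i$ is central. Thus the $e_i$-component of $\hat a(v)$ depends only on the $v_k$ with $k<i$. This gives (i) by successive integration. Let $D$ bound the degrees of these components, and take $w_i=(D+1)^i$. In the variables $R^{-w_i}v_i$, the fields $\hat X_k$ are polynomial with coefficients $O(1/R)$. This gives (ii).
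\end{proof}

\subsection{The rescaling charts}

A \emph{blow-up sequence} is a sequence $(x_j,r_j)$ with $x_j\in\Omega$ and $r_j\to0$, such that $\fk(x_j,r_j)$ converges to some $\fh$. Since $\mathrm{Gr}$ is compact, the last requirement can always be met by passing to a subsequence. With $\fv$ as above, we put $J_j=J(x_j,r_j)$, $A_j=A_{x_j,r_j}$ and $\Psi_j=\Psi_{x_j,r_j}|_\fv$. For large $j$, let $P_j$ be the projection onto $\fv$ along $\fk(x_j,r_j)$. Then
\begin{equation}\label{3-1}
P_j\to P,\qquad A_j=(A_j|_\fv)P_j,\qquad J_j=|\det(A_j|_\fv)|\det(P_jP_j^T)^{1/2}.
\end{equation}

\begin{proposition}\label{blow}
Every blow-up sequence has the following properties.
\begin{enumerate}
\item[(i)] For each $R$ there is $R'$ such that, for large $j$, the map $\Psi_j$ is a diffeomorphism of $\BB_R$ onto its image, $\Psi_j(\BB_R)\subset B(x_j,R'r_j)$, and $B(x_j,Rr_j)\subset\Psi_j(\BB_{R'})$.
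\item[(ii)] In $C^\infty_{\rm loc}(\fv)$ we have $\Psi_j^*V_{r_j}(a)\to\hat a$ and $J_j^{-1}|\det d\Psi_j|\to\det(PP^T)^{-1/2}$. In particular, $X_i^j:=\Psi_j^*(r_jX_i)\to\hat X_i$.
\item[(iii)] $\fh$ is a subalgebra, and $v\mapsto\exp(\fh)\exp v$ is a diffeomorphism of $\fv$ onto $M_\fh$. It carries $\hat a$ to the field induced by $a$, and $\det(PP^T)^{-1/2}dv$ to $\mu_\fh$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $d_i+d_k\le Q$, then $[Y_i,Y_k]=V_1([e_i,e_k])$. Otherwise $[e_i,e_k]=0$, and by (H) the field $[Y_i,Y_k]$ is a combination of $Y_1,\dots,Y_\ell$ with smooth coefficients. Therefore
\begin{equation}\label{3-2}
[V_r(a),V_r(b)](y)=A_{y,r}\big([a,b]+rC_{y,r}(a,b)\big),
\end{equation}
where $C_{y,r}$ is bilinear, smooth in $y$ and polynomial in $r$.

Fix $v\in\fv$, let $\varphi_s$ be the flow of $V_{r_j}(v)$, and put $F_sa=(\varphi_s^*V_{r_j}(a))(x_j)$. By \eqref{3-2},
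\[
F_s'=F_s\circ\big(\ad v+r_jC_{\varphi_s(x_j),r_j}(v,\cdot)\big),\qquad F_0=A_j .
\]
Hence $F_s=A_jT_{j,s}(v)$, where $T_{j,s}(v)\in\mathrm{End}(\fg)$ solves the same equation with initial value $I$. We have $T_{j,s}(v)\to e^{s\ad v}$ and $\det d\varphi_1(x_j)\to1$ in $C^\infty_{\rm loc}$ with respect to $v$, uniformly in $s\in[0,1]$. The variation formula for flows and \eqref{3-1} give
\begin{align*}
d\Psi_j(v)&=d\varphi_1(x_j)\,(A_j|_\fv)\,U_j(v),\qquad U_j(v):=P_j\int_0^1T_{j,s}(v)\,ds\,\Big|_\fv,\\
V_{r_j}(a)(\Psi_j(v))&=d\varphi_1(x_j)\,(A_j|_\fv)\,P_jT_{j,1}(v)a .
\end{align*}
Since $U_j\to U$ and $\det U=1$, the map $\Psi_j$ is a local diffeomorphism on any fixed ball for large $j$. Moreover $\Psi_j^*V_{r_j}(a)=U_j^{-1}P_jT_{j,1}a$. Together with \eqref{3-1}, this proves (ii).

By Gronwall's inequality, the bound on trajectories in Lemma \ref{tri}(i) also holds for the fields $\Psi_j^*V_{r_j}(a)$ when $j$ is large. Thus subunit curves of length at most $Rr_j$ issuing from $x_j$ lift to curves in a fixed ball of $\fv$. This gives the last inclusion in (i), and the other one is \eqref{2-1}.

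We next prove injectivity. Suppose first that $\Psi_j(u)=x_j$, with $u$ in a fixed ball. Then $c(s)=\Psi_j(su)$, $0\le s\le1$, is a closed trajectory of a field with Lipschitz constant $O(r_j)$. Since $\int_0^1c'=0$, we get $\max|c'|\le Cr_j\max|c'|$ (compare \cite{Yor}). For large $j$ this forces $A_ju=c'(0)=0$, so $u=0$.

Now let $\Psi_j(v)=\Psi_j(v')$ with $v,v'\in\BB_R$. Follow the field $-\Psi_j^*V_{r_j}(v)$ for unit time from $v$ and from $v'$. Both curves stay in a fixed ball, and they have the same image under $\Psi_j$ at each time. The first is $s\mapsto(1-s)v$. Hence the second ends at a preimage of $x_j$, which must be $0$. Uniqueness of trajectories gives $v=v'$.

Finally, (ii) and \eqref{3-2} give $[\hat a,\hat b]=\widehat{[a,b]}$. These complete fields therefore generate a right action of $G$ on $\fv$, which is transitive because they span. The stabilizer of $0$ has Lie algebra $\ker P=\fh$, and it is connected because $\fv$ is simply connected. Also $0\cdot\exp v=v$. The measure $dv$ is invariant by Lemma \ref{tri}, and $P:\fh^\perp\to\fv$ multiplies volumes by $\det(PP^T)^{1/2}$. This proves (iii).
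\end{proof}

\section{Estimates near the boundary}

\subsection{Smooth or subanalytic boundaries}

The following inequality replaces Hardy's inequality when characteristic or singular boundary points are present.

\begin{proposition}\label{hardy}
Assume (S) or (An). For each $\eps>0$ there is $\eta\in(0,1)$ such that
\begin{equation}\label{4-1}
\int_{\Omega\setminus\Omega(\eta r)}|u|^2\le\eps\int_\Omega\big(r^2|Xu|^2+|u|^2\big)\qquad\text{for }u\in H^1_{X,0}(\Omega),\ 0<r\le\eta .
\end{equation}
\end{proposition}

\begin{proof}
We claim that for each $\eps'>0$ there is $\eta\in(0,r_0)$ with
\begin{equation}\label{4-2}
|B(x,r)\cap(\Omega\setminus\Omega(\eta r))|\le\eps'|B(x,r)|\qquad(x\in\Omega,\ r\le\eta).
\end{equation}
Otherwise \eqref{4-2} fails along a blow-up sequence, with $r_j\le\eta_j\to0$. Choose $R$ with $B(x_j,2r_j)\subset\Psi_j(\BB_R)$ for large $j$, and put $\Sigma_j=\overline{\BB_R}\cap\Psi_j^{-1}(\partial\Omega)$. Each point of the set on the left of \eqref{4-2} is joined to $\partial\Omega$ inside $B(x_j,2r_j)$ by a subunit curve of length at most $2\eta_jr_j$. By Proposition \ref{blow}, its preimage is within Euclidean distance $C\eta_j$ of $\Sigma_j$. Along a subsequence, $\Sigma_j$ converges to a compact set $\Sigma$. The convergence of the Jacobians gives a contradiction once we show that $|\Sigma|=0$.

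Under (An), the $\Sigma_j$ belong to a definable family and have dimension less than $n$. So Proposition \ref{omin}(i) applies.

Under (S), expand $\varrho(\exp(V_1(b))x_j)$ to order $Q$ in $b$, and substitute $b_i=r_j^{d_i}v_i$. This gives $\varrho\circ\Psi_j=p_j+O(r_j^{Q+1})$ on $\overline{\BB_R}$, where $p_j$ is a polynomial of degree at most $Q$ with
\[
p_j(0)=\varrho(x_j),\qquad dp_j(0)=d\varrho(x_j)\,A_j|_\fv .
\]
By (H), $|d\varrho(x_j)A_j|\ge cr_j^Q|d\varrho(x_j)|$. Also $\varrho+|d\varrho|\ge c$ on $\overline\Omega$. In view of \eqref{3-1}, the norm of the coefficients of $p_j$ satisfies $\|p_j\|\ge cr_j^Q$. Hence a subsequence of $\varrho\circ\Psi_j/\|p_j\|$ converges uniformly on $\overline{\BB_R}$ to a non-zero polynomial. This polynomial vanishes on $\Sigma$, so $|\Sigma|=0$. The claim is proved.

By doubling, we can cover $\Omega$ by balls $B(x_i,r)$, $x_i\in\Omega$, whose doubles have bounded overlap. On each ball apply H\"older's inequality, \eqref{4-2} and Proposition \ref{sob}. Summation gives \eqref{4-1} with $\eps=C(\eps')^{1-2/q}$.
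\end{proof}

\subsection{Non-characteristic boundaries}

\begin{lemma}\label{collar}
Assume (NC). Then $\delta\approx\varrho$ on $\Omega$. For small $r$, for $0<\eta\le1$ and for $u\in H^1_{X,0}(\Omega)$,
\begin{gather}
\int_{\{0<\varrho<r\}}|u|^2\le Cr^2\int_\Omega|Xu|^2,\label{4-3}\\
\int_{\{0<\varrho\le\eta r\}}\frac{dx}{J(x,r)}\le C\eta\,\Phi(r).\label{4-4}
\end{gather}
\end{lemma}

\begin{proof}
Near $\partial\Omega$, the field $Z=|X\varrho|^{-2}\sum_i(X_i\varrho)X_i$ satisfies $Z\varrho=1$. The map $(y,s)\mapsto\exp(sZ)y$, $y\in\partial\Omega$, thus gives collar coordinates in which $\varrho=s$, and $d_X(y,\exp(sZ)y)\le Cs$. So $\delta\le C\varrho$. The reverse bound holds because $X\varrho$ is bounded on $\overline\Omega$. For $u\in C_0^\infty(\Omega)$, inequality \eqref{4-3} follows by integration along the trajectories of $Z$, and it extends by density. Finally, $J(\exp(sZ)y,r)\approx J(y,r)$ for $0\le s\le r$. The left side of \eqref{4-4} is therefore comparable to $\eta r\int_{\partial\Omega}J(y,r)^{-1}dS(y)$. Comparison with the case $\eta=1$ proves \eqref{4-4}.
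\end{proof}

\section{Diagonal asymptotics of the rescaled Dirichlet heat kernel}

\subsection{The limit of the Dirichlet condition}

For a blow-up sequence put $K_j=\Psi_j^{-1}(W\setminus\Omega)$. Suppose that, for a closed and possibly empty set $K\subset\fv$,
\begin{equation}\label{5-1}
\min(1,\dist(v,K_j))\to\min(1,\dist(v,K))\qquad\text{for all }v\in\fv .
\end{equation}
We then call $\hat\Omega=\fv\setminus K$ the \emph{limit domain}. Each compact subset of $\hat\Omega$ misses $K_j$ for large $j$, and each point of $K$ is a limit of points of $K_j$. The functions on the left of \eqref{5-1} are $1$-Lipschitz. If they converge at all rational points, then \eqref{5-1} holds, and $K$ is the zero set of their limit.

We call a blow-up sequence \emph{convergent} in either of two cases:
\begin{itemize}
\item (An) holds, and \eqref{5-1} holds for some $K$;
\item (NC) holds, and $\omega_j=\omega(x_j,r_j)$ converges to some $\omega\in\R^m$.
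\end{itemize}

\begin{lemma}\label{half}
In the second case, $\fm=(\fh,\omega)$ is a model, and \eqref{5-1} holds with $\hat\Omega=\{v:1+\langle\omega,v\rangle>0\}=\Omega_\fm$.
\end{lemma}

\begin{proof}
Since $\varrho+|X\varrho|\ge c$ on $\overline\Omega$ and $\omega_j$ is bounded, we have $\varrho(x_j)\ge cr_j$. Therefore, locally uniformly in $a$ and $v$,
\begin{equation}\label{5-2}
\frac{d\varrho(x_j)A_ja}{\varrho(x_j)}=\langle\omega_j,a\rangle+O(r_j),\qquad
\frac{\varrho(\Psi_j(v))}{\varrho(x_j)}=1+\langle\omega_j,v\rangle+O(r_j).
\end{equation}
The first relation, applied to $a\in\ker A_j$, gives $\omega\perp\fh$. In particular $\langle\omega,\cdot\rangle$ is non-zero on $\fv$ unless $\omega=0$. The second relation then gives the limit domain.
\end{proof}

The next lemma says that the Dirichlet condition survives in the limit. The delicate case is that of a part of $K_j$ which collapses onto a hypersurface.

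\begin{lemma}\label{stab}
Consider a convergent blow-up sequence. Let $u_j\in H^1_{X,0}(\Omega)$ be real, with
\[
\int_\Omega(r_j^2|Xu_j|^2+u_j^2)\,dx\le CJ_j .
\]
If $\tilde u_j=u_j\circ\Psi_j$ converges weakly in $L^2_{\rm loc}(\fv)$ to $u$, then $u\in H^1_{\hat X,0}(\hat\Omega)$.
\end{lemma}

\begin{proof}
By density we may assume $u_j\in C_0^\infty(\Omega)$. Proposition \ref{blow} shows that $X^j\tilde u_j\to\hat Xu$ weakly in $L^2_{\rm loc}$, and that $u,\hat Xu\in L^2(\fv)$. Fix $R$. We first establish two properties.
\begin{enumerate}
\item[(a)] $u=0$ almost everywhere on $K\cap\BB_R$.
\item[(b)] There is a compact set $E$ with $\mathcal H^{n-2}(E)<\infty$ such that each point of $(\partial K\cap\BB_R)\setminus E$ has a neighborhood $O$ in which $\partial K$ is a smooth hypersurface and
\begin{equation}\label{5-3}
\int_{O\cap\{\dist(\cdot,\partial K)<s\}}u^2\,dv\le Cs^2\qquad\text{for small }s>0 .
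\end{equation}
\end{enumerate}
There is nothing to prove if $K\cap\BB_R$ is empty, so we suppose it is not.

\emph{Step 1: the case (NC).} Here $\omega\ne0$, so $\varrho(x_j)\le Cr_j$. Property (a) follows from \eqref{5-2}. By the same formula, for fixed $s$ and large $j$, the map $\Psi_j$ sends $\BB_R\cap\{\dist(\cdot,\partial K)<s\}$ into $\{\varrho<Csr_j\}$. Hence \eqref{4-3} gives (b) with $E=\varnothing$.

\emph{Step 2: the case (An).} Along a subsequence, $K_j\cap\overline{\BB_R}$ has a Hausdorff limit, which agrees with $K$ in $\BB_R$. By Proposition \ref{omin}(i), the set $K\cap\BB_R$ is definable and $|(K\cap\BB_R)\setminus K_j|\to0$. As $\tilde u_j$ vanishes on $K_j$, we obtain (a).

Stratify $\partial K\cap\BB_R$ analytically. In a stratum of dimension $n-1$, the points where all $\hat X_i$ are tangent form a definable set. This set has empty interior in the stratum, because $\hat X$ satisfies H\"ormander's condition. Let $E$ be the closure of the union of these sets and of the strata of lower dimension. Then $\dim E\le n-2$.

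Take a point of $(\partial K\cap\BB_R)\setminus E$. Parametrize a neighborhood of it in $\partial K$ by a map $\psi$, analytic near a small closed ball $B'\subset\R^{n-1}$, and choose $i$ such that $\hat X_i$ is transversal along $\psi(B')$. For small $s_0$, the maps
\[
\Xi_j(y,\tau)=\exp(\tau X_i^j)\psi(y),\qquad (y,\tau)\in B'\times[-s_0,s_0],
\]
converge in $C^1$ to a diffeomorphism $\Xi$ onto its image. For fixed $0<s<s_0$ put
\[
F_j=\{y\in B':\ \Xi_j(y,\tau)\in K_j\text{ for some }|\tau|\le s\}.
\]
These compact sets belong to a definable family, since $\Psi_j\Xi_j(y,\tau)=\exp(\tau r_jX_i)\Psi_j(\psi(y))$. Every $\psi(y)$ is a limit of points of $K_j$. If $y$ is interior to $B'$, these points have the form $\Xi_j(y_j,\tau_j)$ with $(y_j,\tau_j)\to(y,0)$. Thus $F_j\to B'$, and Proposition \ref{omin}(i) gives $|B'\setminus F_j|\to0$.

For $y\in F_j$, the function $\tau\mapsto\tilde u_j(\Xi_j(y,\tau))$ has a zero in $[-s,s]$, and its derivative is $(X_i^j\tilde u_j)(\Xi_j(y,\tau))$. Consequently
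\[
\int_{\Xi_j(F_j\times[-s,s])}\tilde u_j^2\,dv\le Cs^2\int_{\Xi_j(B'\times[-s,s])}|X_i^j\tilde u_j|^2\,dv\le Cs^2,
\]
with $C$ independent of $s$ and of large $j$. The indicator function of the set on the left converges in $L^2$ to that of $\Xi(B'\times[-s,s])$. Weak lower semicontinuity now gives \eqref{5-3}.

\emph{Step 3: approximation.} Write $\mathcal V=H^1_{\hat X,0}(\hat\Omega)$. The truncations of $u$ satisfy (a) and (b) and converge to $u$ in the form norm. We may therefore assume that $u$ is bounded.

Let $\chi\in C_0^\infty(O)$, with $O$ as in (b). Choose smooth functions $0\le\theta_s\le1$ with $|\nabla\theta_s|\le C/s$, equal to $0$ within distance $s/2$ of $\partial K$ and to $1$ beyond distance $s$. By (a), $\theta_s\chi u$ has compact support in $\hat\Omega$, so it lies in $\mathcal V$. By \eqref{5-3} these functions are bounded in $\mathcal V$, and they converge to $\chi u$ in $L^2$. Hence $\chi u\in\mathcal V$. The same conclusion is immediate if the support of $\chi$ misses $\partial K$. By a partition of unity, it holds for all $\chi\in C_0^\infty(\BB_R\setminus E)$.

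The set $E$ has zero Euclidean $2$-capacity; see \cite[Section 4.7]{EG}, and note that $E$ is finite if $n=2$. So there are cut-off functions $0\le\zeta_k\le1$, equal to $1$ near $E$, with $\zeta_k\to0$ in $H^1(\fv)$. Since $u$ is bounded, $(1-\zeta_k)\chi u\to\chi u$ in the form norm for every $\chi\in C_0^\infty(\BB_R)$. As $R$ is arbitrary, $\chi u\in\mathcal V$ for all $\chi\in C_0^\infty(\fv)$. Finally, take $\chi=1$ near $0$ in Lemma \ref{tri}(ii). Then $\chi_Ru\to u$ in the form norm, and so $u\in\mathcal V$.
\end{proof}

\subsection{Convergence of the heat kernels}

Let $\hat L$ be the Dirichlet realization of $-\sum\hat X_i^2$ in $L^2(\hat\Omega,\mu_\fh)$, and let $\hat h$ be its heat kernel.

\begin{proposition}\label{conv}
For a convergent blow-up sequence with $0\in\hat\Omega$, and for every $t>0$,
\[
J_j\,h_D(x_j,x_j,tr_j^2)\to\hat h(0,0,t).
\]
\end{proposition}

\begin{proof}
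Consider $L_j=-r_j^2\triangle_X$ in $L^2(\Omega,dx/J_j)$, with inner product $(\cdot,\cdot)_j$. For real $f\in C_0^\infty(\hat\Omega)$ and large $j$, the function $f_j=f\circ\Psi_j^{-1}$ belongs to $C_0^\infty(\Omega)$, and $(f_j,f_j)_j\to(f,f)$.

For $z>0$, the functions $u_j=(L_j+z)^{-1}f_j$ satisfy the energy bound of Lemma \ref{stab}. Any subsequential weak limit $u$ of $u_j\circ\Psi_j$ thus lies in $H^1_{\hat X,0}(\hat\Omega)$. Test the equation for $u_j$ against $\varphi\circ\Psi_j^{-1}$, where $\varphi\in C_0^\infty(\hat\Omega)$. In the limit, Proposition \ref{blow} gives $(\hat Xu,\hat X\varphi)+z(u,\varphi)=(f,\varphi)$. Hence $u=(\hat L+z)^{-1}f$, and
\[
((L_j+z)^{-1}f_j,f_j)_j\to((\hat L+z)^{-1}f,f)\qquad(z>0).
\]
The functions $s\mapsto(s+z)^{-1}$ span a dense subspace of the continuous functions on $[0,\infty)$ vanishing at infinity. By the spectral theorem,
\begin{equation}\label{5-4}
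(e^{-tL_j}f_j,f_j)_j\to(e^{-t\hat L}f,f).
\end{equation}

The kernel of $e^{-tL_j}$ is $k_j(y,y',t)=J_jh_D(y,y',tr_j^2)$. Since $0\in\hat\Omega$, lifting subunit curves shows that $B(x_j,\eta r_j)\subset\Omega$ for some $\eta>0$ and all large $j$. By \eqref{2-2}, the $k_j$ are uniformly bounded for $y,y'$ in this ball and times in $(t/2,2t)$. Applying \eqref{2-3} in each space variable, and then \eqref{2-1}, we get for small $\eps$
\[
|k_j(y,y',t)-k_j(x_j,x_j,t)|\le C\eps^\alpha\qquad\text{for }y,y'\in\Psi_j(\BB_{\eps^Q}).
\]
In \eqref{5-4} take $f\ge0$ supported in $\BB_{\eps^Q}$, with $\int f\,d\mu_\fh=1$. Then
\[
\limsup_{j\to\infty}|k_j(x_j,x_j,t)-(e^{-t\hat L}f,f)|\le C\eps^\alpha .
\]
The kernel $\hat h$ is continuous by hypoellipticity, so the result follows as $\eps\to0$.
\end{proof}

\begin{proposition}\label{model}
For each $t>0$, the function $\kappa_t$ is bounded and continuous on $\mathrm{Gr}\times\R^m$. If $\fm$ is a model, then $\kappa_t(\fm)=h_\fm(o,o,t)$.
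\end{proposition}

\begin{proof}
We have $0\le h_\omega\le h_0$, and $h_0(\cdot,t)$ is a Schwartz function \cite[Chapter 1]{FS}. This gives boundedness.

Let $g_t$ be the diffusion on $G$ generated by $\sum e_i^2$ and started at the identity. The $\R^m$-component $b_t$ of $\log g_t$ is a Brownian motion. A Dirichlet heat kernel is the transition density of the killed diffusion \cite[Section 4.4]{FOT}. Thus $h_\omega(\cdot,t)$ is the density of $g_t$ on the event $\{\min_{s\le t}\langle\omega,b_s\rangle>-1\}$.

Let $(\fk_j,\omega_j)\to(\fk,\omega)$. The indicators of these events converge almost surely, so $h_{\omega_j}\to h_\omega$ as distributions. By hypoellipticity, the convergence is locally uniform in $G_\omega\times(0,\infty)$. Near any point outside $\overline{G_\omega}$, the kernels vanish for large $j$. The remaining set $\{\langle\omega,a\rangle=-1\}$ meets $\fk$ in a null set of $\fk$. Write $\fk_j=O_j\fk$ with rotations $O_j\to I$. Dominated convergence gives $\kappa_t(\fk_j,\omega_j)\to\kappa_t(\fk,\omega)$.

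If $\fm=(\fh,\omega)$ is a model, then $o\cdot g_t$ is the diffusion on $M_\fh$ generated by $\sum\hat X_i^2$. It leaves $\Omega_\fm$ exactly when $g_t$ leaves $G_\omega$. With our normalization of $\mu_\fh$, integration over cosets gives
\[
h_\fm(o,o\cdot g,t)=\int_\fh h_\omega(\exp(a)g,t)\,da
\]
for almost every $g\in G_\omega$. Both sides are continuous on $G_\omega$, so we may take $g$ to be the identity.
\end{proof}

By the continuity theorem for Laplace transforms \cite[XIII.1]{Fel}, the map $\fm\mapsto\sigma_\fm$ is vaguely continuous. Hence $w$ is upper semicontinuous, and $w\le e\kappa_1\le C$.

\section{Proofs of Theorem \ref{thm1}, Theorem \ref{thm2} and Theorem \ref{thm3}}

\subsection{Proof of Theorem \ref{thm1}}

\begin{proof}
If $\varrho(x)\ge\eta r$, then $|\omega(x,r)|\le C/\eta$. Every sequence of such pairs with $r_j\to0$ therefore has a convergent blow-up subsequence. Along it, $\fd(x_j,r_j)$ tends to a model $\fm$ by Lemma \ref{half}. By Propositions \ref{conv} and \ref{model}, both terms in \eqref{1-4} tend to $h_\fm(o,o,t)$. This proves \eqref{1-4}.

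For $t=1$, both terms are bounded on all of $\Omega$. We integrate their difference against $dx/J(x,r)$ and use \eqref{4-4}. The error in \eqref{1-5} is then at most $(C\eta+o(1))\Phi(r)$, where $\eta$ is arbitrary.
\end{proof}

The same argument shows that the distance from $\fd(x,r)$ to the set of models tends to zero uniformly on $\{\varrho\ge\eta r\}$. By \eqref{4-4}, nearest models satisfy \eqref{1-7}.

\subsection{Proof of Theorem \ref{thm2}}

\begin{proof}
For small $s$, let $\cP(s)$ be the largest number of disjoint balls $B(x_i,s)\subset\Omega$. The functions $(s/2-d_X(x_i,\cdot))_+$ have disjoint supports. By doubling, their Rayleigh quotients are at most $Cs^{-2}$. Thus
\begin{equation}\label{6-1}
\lambda_{\cP(s)}\le Cs^{-2}.
\end{equation}

Next take a maximal $2s$-separated set $\{y_i\}$ in $\Omega(s)$. It has at most $\cP(s)$ points, and the balls $B(y_i,2s)$ cover $\Omega(s)$ with bounded overlap. Suppose that $u\in H^1_{X,0}(\Omega)$ has mean zero on each of these balls. Proposition \ref{sob} gives $\int_{\Omega(s)}|u|^2\le Cs^2\int|Xu|^2$. Proposition \ref{hardy}, with $\eps=1/2$ and $r=s/\eta$, then gives
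\[
\int_\Omega|u|^2\le2\int_{\Omega(s)}|u|^2+\eta^{-2}s^2\int_\Omega|Xu|^2\le Cs^2\int_\Omega|Xu|^2 .
\]
By the min-max principle,
\begin{equation}\label{6-2}
\lambda_{\cP(s)+1}\ge cs^{-2}.
\end{equation}
Taking $s=\rho_k/2$ in \eqref{6-1} and $s=2\rho_k$ in \eqref{6-2}, we get $\lambda_k\approx\rho_k^{-2}$ for large $k$. The remaining finitely many $k$ only affect the constants.

The covering above shows that $\Theta(s)\le C\cP(s)$. Conversely, if $B(x,2s)\subset\Omega$, then $B(x,s)\subset\Omega(s)$, and this ball contributes at least $c$ to $\Theta(s)$. So $\cP(2s)\le C\Theta(s)$. Now \eqref{1-6} follows from \eqref{6-1} and \eqref{6-2}.

Under (NC), Lemma \ref{collar} gives a fixed $\eta>0$ such that, for small $r$,
\[
\Phi(\eta r)\ge\Theta(\eta r)\ge\int_{\Omega(\eta r)}\frac{dx}{J(x,r)}\ge\tfrac12\Phi(r)\ge\tfrac12\eta^{nQ}\Phi(\eta r).
\]
Thus $\Theta\approx\Phi$. Since $\Phi(Cr)\approx\Phi(r)$, the last assertion follows.
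\end{proof}

\subsection{Proof of Theorem \ref{thm3}}

We do not assume that $\Phi$ is regularly varying, so Karamata's theorem is not available. In its place we use the following lower bound for the number of eigenvalues in an interval.

\begin{proposition}\label{gap}
Assume (NC), and let $0<a<b$. There is $c>0$ such that, for all small $r$,
\[
\#\{k:a<r^2\lambda_k<b\}\ge c\,\Phi(r).
\]
\end{proposition}

\begin{proof}
By \eqref{4-4}, fix $\eta$ such that $\{\varrho\ge\eta r\}$ carries at least half of $\Phi(r)$. We claim that, for some $R_0$,
\begin{equation}\label{6-3}
\sum_{a<r^2\lambda_k<b}\ \int_{B(x,R_0r)}\phi_k^2\,dy\ge\frac34\qquad\text{if }r<1/R_0\text{ and }\varrho(x)\ge\eta r .
\end{equation}
This implies the proposition. Indeed, we integrate \eqref{6-3} against $dx/J(x,r)$, and use Fubini's theorem and the bound $\int_{B(y,R_0r)}dx/J(x,r)\le C$.

Suppose that \eqref{6-3} fails at $(x_j,r_j)$ with $R_0=j$. Pass to a convergent blow-up subsequence, with model $(\fh,\omega)$. If $\omega\ne0$, put $\xi=\omega/|\omega|$. If $\omega=0$, take any unit vector $\xi\in\R^m$ orthogonal to $\fh$. Such a vector exists, because a subalgebra which projects onto $\fg/[\fg,\fg]$ equals $\fg$.

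In both cases $\hat\Omega$ contains the non-empty set $\{v\in\fv:\langle\xi,v\rangle>0\}$. The map $\exp z\mapsto\langle\xi,z\rangle$ is a homomorphism $G\to\R$ which vanishes on $\exp\fh$. Hence $\hat X_k\langle\xi,v\rangle=\xi_k$.

Choose $0\ne\chi\in C_0^\infty(\fv)$ supported where $\xi_kv_k>0$ for every coordinate $v_k$ of $\fv$ with $\xi_k\neq0$. The functions $\chi_R$ of Lemma \ref{tri} are then supported in $\hat\Omega$. Put $E=(a+b)/2$ and $f=e^{i\sqrt E\langle\xi,v\rangle}\chi_R$. We have
\[
(\hat L-E)f=-e^{i\sqrt E\langle\xi,v\rangle}\sum_{k=1}^m\big(\hat X_k^2\chi_R+2i\sqrt E\,\xi_k\hat X_k\chi_R\big).
\]
The ratio of $\|\chi_R\|_2^2$ to the measure of the support of $\chi_R$ does not depend on $R$. So we can fix $R$ with $\|(\hat L-E)f\|_2<\frac{b-a}4\|f\|_2$.

By Proposition \ref{blow}(ii), the coefficients of $-r_j^2\triangle_X$ in the chart $\Psi_j$ converge to those of $\hat L$. Thus, for large $j$, the function $f_j=f\circ\Psi_j^{-1}\in C_0^\infty(\Omega)$ satisfies $\|(-r_j^2\triangle_X-E)f_j\|_2\le\frac{b-a}4\|f_j\|_2$. The spectral theorem and the Cauchy--Schwarz inequality give
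\[
\frac34\|f_j\|_2^2\le\sum_{a<r_j^2\lambda_k<b}|(f_j,\phi_k)|^2\le\|f_j\|_2^2\sum_{a<r_j^2\lambda_k<b}\ \int_{\operatorname{supp}f_j}\phi_k^2\,dy .
\]
The support of $f_j$ lies in $B(x_j,R'r_j)$ for a fixed $R'$. For $j>R'$ this contradicts the choice of $(x_j,r_j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $\sigma_{x,r}$ be the measure on $[0,\infty)$ given by
\[
\sigma_{x,r}(f)=J(x,r)\sum_kf(r^2\lambda_k)\phi_k(x)^2 .
\]
Its Laplace transform is $J(x,r)h_D(x,x,tr^2)$. Fix a continuous function $f$ with compact support in $[0,\infty)$. By \eqref{2-2} and Proposition \ref{model}, the numbers $\sigma_{x,r}(f)$ and $\sigma_\fm(f)$ are uniformly bounded.

Given $\eta,\theta>0$, there is $\theta'>0$ such that
\begin{equation}\label{6-4}
|\sigma_{x,r}(f)-\sigma_\fm(f)|\le\theta
\end{equation}
whenever $r<\theta'$, $\varrho(x)\ge\eta r$, and $\fm$ is a model within distance $\theta'$ of $\fd(x,r)$. Otherwise there would be a sequence of counterexamples along which $r_j\to0$, and $\fd(x_j,r_j)$ and $\fm_j$ tend to the same model $\fm$. By \eqref{1-4} and Proposition \ref{model}, the Laplace transforms of $\sigma_{x_j,r_j}$ and $\sigma_{\fm_j}$ would both tend to that of $\sigma_\fm$. Both sequences would then converge vaguely to $\sigma_\fm$, a contradiction.

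We integrate \eqref{6-4} against $dx/J(x,r)$, and estimate the excluded points by \eqref{4-4} and \eqref{1-7}. Since $\eta$ and $\theta$ are arbitrary,
\begin{equation}\label{6-5}
\sum_kf(r^2\lambda_k)=\int_\Omega\frac{\sigma_{\fm(x,r)}(f)}{J(x,r)}\,dx+o(\Phi(r)).
\end{equation}
Apply \eqref{6-5} to functions $f_\pm$ with
\[
\mathbf 1_{[0,1-\eps/2]}\le f_-\le\mathbf 1_{[0,1]}\le f_+\le\mathbf 1_{[0,1+\eps/2]}.
\]
With $\lambda=r^{-2}$, we obtain
\[
N((1-\eps/2)\lambda)-o(\Phi(r))\le\cW(\lambda)\le N((1+\eps/2)\lambda)+o(\Phi(r)).
\]
Proposition \ref{gap}, applied to the intervals $(1-\eps,1-\eps/2)$ and $(1+\eps/2,1+\eps)$, absorbs the two errors. This proves \eqref{1-9}.

Let $\lambda_k^*$ be the infimum in \eqref{1-10}. The function $\cW$ is bounded on bounded subsets of $[1,\infty)$, so $\lambda_k^*\to\infty$. For large $k$, \eqref{1-9} therefore gives $\lambda_k/(1+\eps)\le\lambda_k^*\le\lambda_k/(1-\eps)$, which proves \eqref{1-10}. It also gives $\cW(\lambda/(1+\eps))\le N(\lambda)\le\cW(\lambda/(1-\eps))$ for large $\lambda$, and the last assertion follows.
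\end{proof}

\section{Proof of Theorem \ref{thm4}}

The heat kernel need not be definable. We show instead that, after rescaling, it can be approximated by definable step functions.

\begin{proof}
\emph{Step 1: the order of growth.} For $x\in\Omega$, let $\delta'(x)$ be the infimum of the $r\in(0,r_0]$ for which $\Psi_{x,r}(\{|a|\le1\})\not\subset\Omega$. If there is no such $r$, put $\delta'(x)=r_0$. This function is definable, and $\delta'\approx\delta$ by Proposition \ref{nsw}. Proposition \ref{omin}(ii) gives
\[
\Theta'(r):=\int_{\{\delta'>r\}}\frac{dx}{J(x,r)}\sim c_0\vartheta(r),\qquad\vartheta(r)=r^{-2\gamma}|\log r|^\beta,
\]
with $c_0>0$, $\gamma$ rational and $\beta$ a non-negative integer. The bounds on $J$ imply $n\le2\gamma\le\tilde\nu$. Since $C^{-1}\Theta'(Cr)\le\Theta(r)\le C\Theta'(r/C)$, Theorem \ref{thm2} yields $N(r^{-2})\approx\vartheta(r)$. Consequently
\begin{equation}\label{7-1}
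c\,\vartheta(r)\le\sum_ke^{-r^2\lambda_k}\le\sum_k(1+r^2\lambda_k)e^{-r^2\lambda_k}\le C\vartheta(r).
\end{equation}

\emph{Step 2: removal of the boundary layer.} Fix $\varphi\in C(\overline\Omega)$ and $\eps>0$. Apply Proposition \ref{hardy} to each $\phi_k$, multiply by $e^{-r^2\lambda_k}$, and sum. By \eqref{7-1}, there is $\eta\in(0,1)$ such that, for small $r$,
\begin{equation}\label{7-2}
\int_{\{\delta'\le\eta r\}}h_D(x,x,r^2)\,dx\le\eps\,\vartheta(r).
\end{equation}
For this $\eta$ we also have
\begin{equation}\label{7-3}
\int_{\{\delta'>\eta r\}}\frac{dx}{J(x,r)}\le\Theta'(\eta r)\le C_\eta\vartheta(r).
\end{equation}

\emph{Step 3: definable approximation.} On $\mathcal U=\{(x,r)\in\Omega\times(0,r_0):\delta'(x)>\eta r\}$ put
\[
F(x,r)=\varphi(x)J(x,r)h_D(x,x,r^2).
\]
Let $g_1,g_2,\dots$ enumerate the following bounded definable functions of $(x,r)$:
\begin{itemize}
\item the coordinates of $x$;
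\item the entries of the orthogonal projection onto $\fk(x,r)$;
\item the functions $\min\big(1,\dist(v,\fv\cap\Psi_{x,r}^{-1}(W\setminus\Omega))\big)$, where $\fv$ runs over the $n$-dimensional coordinate subspaces of $\fg$, and $v$ over the rational points of $\fv$.
\end{itemize}
We claim that there is an integer $l$ such that
\begin{equation}\label{7-4}
|F(x,r)-F(x',r')|\le\eps/C_\eta
\end{equation}
for any two points of $\mathcal U$ with $r,r'<1/l$ and $|g_i(x,r)-g_i(x',r')|\le1/l$ for all $i\le l$.

If not, a diagonal argument gives two sequences in $\mathcal U$ which violate \eqref{7-4}, whose radii tend to zero, and along which every $g_i$ has the same limit. They are convergent blow-up sequences with the same $\fh$, the same $\hat\Omega$, and the same limit point in $\overline\Omega$. The condition $\delta'(x)>\eta r$ implies $\Psi_{x,r}(\{|a|\le\eta^Q\})\subset\Omega$, so $0\in\hat\Omega$. By Proposition \ref{conv}, $F$ has the same limit along both sequences. This contradiction proves the claim.

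Divide the ranges of $g_1,\dots,g_l$ into intervals of length at most $1/l$. This partitions $\mathcal U\cap\{r<1/l\}$ into finitely many definable sets $\mathcal U_p$. On each of them, $F$ differs from a constant $c_p$ by at most $\eps/C_\eta$. Put
\[
I_p(r)=\int_{\{x:\,(x,r)\in\mathcal U_p\}}\frac{dx}{J(x,r)} .
\]
By \eqref{7-3}, the ratio $I_p/\vartheta$ is bounded near $0$. By Proposition \ref{omin}(ii), it therefore has a finite limit as $r\to0$.

\emph{Step 4: conclusion.} Combining \eqref{7-2}--\eqref{7-4}, we get for small $r$
\[
\Big|\frac1{\vartheta(r)}\int_\Omega\varphi(x)h_D(x,x,r^2)\,dx-\sum_pc_p\frac{I_p(r)}{\vartheta(r)}\Big|\le(1+\|\varphi\|_\infty)\,\eps .
\]
As $\eps$ is arbitrary, the first term has a finite limit $T(\varphi)$. The functional $T$ is linear and positive, and $T(1)>0$ by \eqref{7-1}. For $\varphi>0$, Karamata's Tauberian theorem \cite[XIII.5]{Fel} gives
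\[
\sum_{\lambda_k\le\lambda}\int_\Omega\varphi\,\phi_k^2\,dx\sim\frac{2^{-\beta}\,T(\varphi)}{\Gamma(\gamma+1)}\,\lambda^\gamma(\log\lambda)^\beta .
\]
The choice $\varphi=1$ gives the asymptotics of $N$, and inversion gives those of $\lambda_k$. The measures in the theorem converge weakly to $T/T(1)$.
\end{proof}

\section{Some Examples}

\begin{ex}\label{ex1}
Let $\psi\in C^\infty(\R^3)$ be any real function, and let
\[
X_1=\partial_1-\tfrac12x_2\partial_3,\qquad X_2=\partial_2+\tfrac12x_1\partial_3,\qquad X_3=\psi(x)\partial_3 .
\]
The operator degenerates on $\{\psi=0\}$, which can be any closed set. We claim that, if $\Omega$ satisfies (NC), then
\begin{equation}\label{8-1}
N(\lambda)\sim\cW_0(\lambda):=\frac{\lambda^2}{\pi^2}\sum_{l=0}^\infty\int_\Omega\frac{dx}{\big(2l+1+\sqrt{(2l+1)^2+4\lambda\psi(x)^2}\,\big)^2}.
\end{equation}

Take $Q=2$ and $(e_4,e_5,e_6)=([e_1,e_2],[e_1,e_3],[e_2,e_3])$, and write $\psi_i=X_i\psi$. Then
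\[
\fk(x,r)^\perp=\mathrm{span}(e_1,\,e_2,\,\psi e_3+re_4+r\psi_1e_5+r\psi_2e_6),\qquad J=r^3\big(\psi^2+r^2(1+\psi_1^2+\psi_2^2)\big)^{1/2}.
\]
Define $\fh(x,r)$ and $J_0\approx J$ by deleting $\psi_1$ and $\psi_2$ from these formulas. Then $\fh(x,r)$ is the kernel of the homomorphism from $\fg$ onto the Heisenberg algebra which sends $e_1,e_2,e_3$ to $rX_1,rX_2,rc\,\partial_3$, where $c=\psi(x)$ is frozen. So $\fm(x,r)=(\fh(x,r),0)$ is a model.

Any sets $E_r\subset\Omega$ with $|E_r|=O(r)$ satisfy $\int_{E_r}dx/J=o(\Phi(r))$. To see this, note that $J\approx r^3(|\psi|+r)$. If $1/\psi\notin L^1(\Omega)$, then $r^3\Phi(r)\to\infty$, while $r^3\int_{E_r}dx/J$ is bounded. If $1/\psi\in L^1(\Omega)$, then $r^3\int_{E_r}dx/J\to0$, while $r^3\Phi(r)$ is bounded below.

For fixed $\eps$, the set $\{|\omega|>\eps\}$ has measure $O(r)$. So does the set $\{r(|\psi_1|+|\psi_2|)>\eps(|\psi|+r)\}$, because $|\psi|\le Cr/\eps$ and $|\nabla\psi|\ge\eps/C$ on it. Outside these two sets, $\dist(\fm,\fd)$ and $|J/J_0-1|$ are $O(\eps)$. Hence \eqref{1-7} holds, and replacing $J$ by $J_0$ changes \eqref{1-8} by $o(\Phi)$.

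The quantity $w(\fm)/J_0$ is the diagonal value of the spectral projection of $-(X_1^2+X_2^2+c^2\partial_3^2)$ on $\R^3$ for the interval $[0,\lambda]$, where $\lambda=r^{-2}$. After Fourier transformation in $x_3$, this operator has the Landau levels $(2l+1)|\zeta|+c^2\zeta^2$, each of density $|\zeta|/2\pi$. Thus $w(\fm)/J_0=(4\pi^2)^{-1}\sum_l\zeta_l^2$, where $\zeta_l>0$ solves $(2l+1)\zeta+c^2\zeta^2=\lambda$. The integral of this expression over $\Omega$ is $\cW_0(\lambda)$. Since $\cW\approx\Phi$ by Theorems \ref{thm2} and \ref{thm3}, we have $\cW\sim\cW_0$. Finally, $\cW_0(\lambda)\le\cW_0(s\lambda)\le s^2\cW_0(\lambda)$ for $s\ge1$. The last assertion of Theorem \ref{thm3} now gives \eqref{8-1}.

In \cite[Example 8.2]{CC} the zero set of $\psi$ has volume $9\pi/4$, and \eqref{8-1} becomes $N(\lambda)\sim9\pi\lambda^2/128$. Formula \eqref{8-1} applies equally when $\psi$ vanishes to infinite order on a Cantor set of measure zero.
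\end{ex}

The second example shows that \eqref{1-2} can fail on a smooth domain.

\begin{ex}\label{ex2}
In $\R^2$ let
\[
X=(\partial_x,\ x^6\partial_y,\ y^2\partial_y),\qquad\Omega=\{x^2+(y-1)^2<1\}.
\]
The origin is the only characteristic point of $\partial\Omega$. Give $x$ and $y$ the weights $1$ and $3$. A commutator with $a$ entries $X_1$ and $b\ge1$ other entries has the form $f\partial_y$, where $f$ is zero or a homogeneous polynomial of weighted degree $3b-a+3$. So $r^{a+b}|f|\le Cr(|x|+|y|^{1/3}+r)^6$ on $\Omega$. Using $X_2$, $X_3$ and $(\ad X_1)^6X_2$ for the lower bound, we find
\[
J\approx r^2(x^6+y^2+r^6).
\]
The set $\Omega\cap\{y<r^3\}$ has area comparable to $r^{9/2}$, and $J\approx r^8$ on it. Hence $\Phi(r)\ge cr^{-7/2}$.

On the other hand, $\delta\le\sqrt{2y}$ on $\Omega$, so
\[
\Theta(r)\le Cr^{-2}\int_{r^2/2}^2y^{-3/2}\,dy\le Cr^{-3}.
\]
Consider a subunit curve of length at most $2r$ starting in the rectangle $\{|x|<r,\ 10r^2<y<11r^2\}$. Along it, $|x|\le3r$ and $y$ changes by $O(r^5)$. For small $r$ this rectangle therefore lies in $\Omega(r)$, which gives $\Theta(r)\ge cr^{-3}$. By Theorems \ref{thm2} and \ref{thm4}, there are $c,c'>0$ such that
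\[
N(\lambda)\sim c\lambda^{3/2},\qquad\text{whereas}\qquad\int_\Omega\frac{dx\,dy}{|B((x,y),\lambda^{-1/2})|}\ge c'\lambda^{7/4}\quad\text{for large }\lambda .
\]
\end{ex}

\end{document}
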